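\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\ov}[1]{\overline{#1}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defin}[teo]{Definition}

\title[The local alternative of Brunella]{Invariant sets of germs of codimension one holomorphic foliations: the local alternative of Brunella}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
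We study the closed invariant sets adherent to the origin of an arbitrary germ of codimension one holomorphic foliation on $(\C^n,0)$, $n\geq3$. Such a set contains an invariant hypersurface, or contains a leaf which, like all the nearby leaves, reaches the origin along an analytic curve, or accumulates on a generically dicritical or nodal component of the singular locus. This proves in every dimension the local version of Brunella's alternative, in the form obtained by Cano, Ravara-Vago and Soares for a special class in dimension three. We also show that the unconditional form of the alternative is false: there is a germ on $(\C^3,0)$ without invariant surface having an open set of leaves, adherent to the origin, which contain no analytic curve through the origin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topological classification of foliation germs on $(\C^2,0)$, from the monodromy of Mar\'{\i}n and Mattei \cite{MM} to the universal deformations of Mar\'{\i}n, Mattei and Salem \cite{MMS}, rests on a precise picture of the way the leaves approach the singular point:
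\begin{enumerate}[a)]
\item there is always a separatrix \cite{CS},
\item every closed invariant set adherent to the origin contains a separatrix or a nodal separator\footnote{A reduced singularity is \textbf{nodal} if the ratio $\mu$ of its eigenvalues is a positive irrational number. It is then linearizable, and the invariant real hypersurfaces $|y|=c|x|^\mu$, or their images by a reduction map, are the \textbf{nodal separators} of \cite{MM}.} \cite{CR},
\item the nodal singularities and the dicritical components cut the exceptional divisor into pieces that can be studied independently \cite{MMS,MMSsurvey}.
\end{enumerate}
In this paper we determine what becomes of a) and b) for codimension one foliations in higher dimension.

\medskip

Statement a) remains true for non-dicritical germs \cite{CC,CM}. It fails for the cone over a foliation of $\PP^2$ without invariant algebraic curve \cite{J}, but the leaves of a cone are unions of lines through the origin. Brunella's alternative asserts the analogous dichotomy on $\PP^3$: either there is an invariant algebraic surface, or the leaves are unions of algebraic curves. Its local version, studied by Cano, Ravara-Vago and Soares \cite{CRS,CRV}, is the following question. \textit{If a germ has no invariant hypersurface, does every leaf in a suitable neighborhood of the origin contain an analytic curve through the origin?}

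Let $\F$ be a foliation of codimension one on an open set $U\ni0$ of $\C^n$, defined by an integrable holomorphic form $\omega$ whose zero set $\Sing(\F)$ has codimension at least two. A \textbf{closed invariant set} is a closed subset $M$ of $U\setminus\Sing(\F)$ which is a union of leaves. We write $\ov M$ for its closure in $U$. We say that $M$, or a leaf, \textbf{contains} a germ of analytic set $V\not\subset\Sing(\F)$ if it contains $V\setminus\Sing(\F)$. A leaf is \textbf{free} if it has a point with a neighborhood such that every leaf meeting this neighborhood contains a germ of analytic curve at the origin. A codimension two component of $\Sing(\F)$ is \textbf{wild} if, at its generic point, $\F$ is dicritical or has a nodal singularity in its reduction, and it is \textbf{tame} otherwise; see Section~\ref{secEqui}.

\medskip

\noindent\textbf{Main Theorem.} \textit{Let $n\geq3$ and let $M$ be a closed invariant set of $\F$ with $0\in\ov M$. Then at least one of the following properties holds:
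\begin{enumerate}
\item $M$ contains a germ at the origin of invariant analytic hypersurface,
\item $M$ contains a free leaf,
\item $\ov M$ meets the wild components of $\Sing(\F)$ at points different from the origin and arbitrarily close to it.
\end{enumerate}}

\medskip

\noindent No assumption is made on $\F$. In particular saddle-nodes, resonances and small divisors are allowed. The first consequence is the local alternative.

\medskip

\noindent\textbf{Corollary A.} \textit{A germ on $(\C^n,0)$, $n\ge3$, has an invariant hypersurface, or a wild component, or a fundamental system of neighborhoods of the origin in each of which every leaf contains an analytic curve through the origin.}

\medskip

\noindent The second one says that the invariant hypersurfaces govern all the leaves, as separatrices do in the plane when there is no nodal singularity.

\medskip

\noindent\textbf{Corollary B.} \textit{Let $\F$ be a non-dicritical germ on $(\C^n,0)$, $n\geq3$, without wild component. In a small ball, choose a disc transverse to each invariant hypersurface at a regular point of $\F$. Then $\Sing(\F)$ and the leaves meeting these discs fill a neighborhood of the origin.}

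\medskip

\noindent The wild components cannot be removed from Corollary A, so that the question above has a negative answer.

\medskip

\noindent\textbf{Theorem C.} \textit{There is a germ of foliation on $(\C^3,0)$, without invariant surface and without generically dicritical singular curve, with the following property. Every small enough open neighborhood of the origin contains an open union of leaves, adherent to the origin, none of which contains an analytic curve through the origin.}

\medskip

The closest earlier work is \cite{CRS}, continued in \cite{CRV}. It concerns dimension three and foliations without saddle-nodes. There the question is answered positively when the reduction has no nodal component, and Corollary A is proved for the so-called RICH foliations, whose reduction has no compact curve among its centers. The relation between nodal components and invariant hypersurfaces is further studied in \cite{CMR}. Our example has a nodal wild component. We do not know if there is an example whose wild components are all generically dicritical and without nodal singularity.

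\bigskip

The text is arranged as follows.

\medskip

- Chapter~\ref{secInv} shows that a closed invariant set meets every surface through one of its limit points (Lemma~\ref{section}). This is a local form of the pseudoconvexity argument used by Lins Neto \cite{LN2}. We also prove the version of the theorem of Camacho and Rosas that we need (Proposition~\ref{plane}).

\medskip

- In Chapter~\ref{secRed} we recall the reduction of singularities in dimension three and we study its compact nodal curves. The key result (Proposition~\ref{maxprinciple}) is a discrete maximum principle which compares, along such a curve, the vanishing order of $\omega$ with that of a linear form.

\medskip

- The Main Theorem is proved in Chapter~\ref{secProof}, first for $n=3$ (Theorem~\ref{dim3}) and then for every $n$ by the extension method of Cano and Mattei.

\medskip

- In Chapter~\ref{secEx} we construct foliations by gluing along annuli of the exceptional divisor, as is done in dimension two in \cite{LN1,MMS}. Starting from a plane germ, we destroy all its separatrices without changing the rest of its reduction (Theorem~\ref{surgery}). This gives Theorem~C.

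\section{Closed invariant sets}\label{secInv}

\subsection{Sections by surfaces}
The definition of a closed invariant set makes sense on any complex manifold $X$ with a foliation of codimension one.

\begin{lema}\label{section}
Let $M$ be a closed invariant set, $p\in\ov M$, and let $g:(\C^2,0)\to(X,p)$ be a holomorphic germ. Then $0$ is not an isolated point of $g^{-1}(\ov M)$.
\end{lema}

\begin{proof}
We work in a chart at $p$. Suppose that $g^{-1}(\ov M)\cap\beta=\{0\}$ for a small closed ball $\beta$ centered at $0$. Choose $p'\in M$ so close to $p$ that $g':=g+p'-p$ satisfies $g'(\partial\beta)\cap\ov M=\emptyset$. Let $f$ be a holomorphic function on the chart vanishing on the singular locus, with $f(p')\neq0$. The upper semicontinuous function
\[
\zeta\mapsto\|\zeta\|^2+\log|f(g'(\zeta))|
\]
has a finite maximum on the compact set $g'^{-1}(\ov M)\cap\beta$. It is attained at a point $\zeta_0$ interior to $\beta$, and $g'(\zeta_0)\in M$. The preimage by $g'$ of the plaque through $g'(\zeta_0)$ contains an analytic curve through $\zeta_0$. This contradicts the maximum principle, since the function is strictly plurisubharmonic near $\zeta_0$.
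\end{proof}

\subsection{Dimension two}
The two results of this section are essentially due to Camacho and Rosas \cite{CR}. We prove them in the exact form used later. Separatrices are convergent unless otherwise stated.

\begin{lema}\label{reduced}
Let $M$ be a closed invariant set adherent to a reduced non-nodal singular point of a plane foliation, and disjoint from its separatrices. Then $\ov M$ contains both separatrices if the point is non-degenerate, and contains the strong separatrix if it is a saddle-node.
\end{lema}

\begin{proof}
If the ratio $\lambda$ of the eigenvalues is not real, the foliation is linearizable. Along a leaf $(xe^t,ye^{\lambda t})$ we can increase the modulus of either coordinate while keeping that of the other one fixed. If $\lambda<0$ and the separatrices are the axes, the lift to a leaf of a radial path increasing one coordinate decreases the modulus of the other one, as in \cite{MaMo}. In both cases $\ov M$ contains a regular point of each separatrix, hence the whole separatrix.

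A saddle-node is defined by $x^{k+1}\partial_x+(y+x\,a(x,y))\partial_y$ with $k\geq1$. Fix $C>2\sup|a|$. Let $(x_0,y_0)\in M$ be close to the origin, with $|y_0|>C|x_0|$, and lift to its leaf the radial path joining $y_0$ to a fixed small circle $|y|=r$. With $s=\log|y|$ we have $|dx/ds|\leq2|x|^{k+1}$ as long as $|y|\geq C|x|$, so this last inequality persists. The parameter $s$ runs over an interval of length $O(\log(1/|x_0|))$, and therefore $|x|\leq 2|x_0|$ along the lift.

Suppose that $\ov M$ does not contain the strong separatrix $\{x=0\}$. By the above, near the origin $M$ is contained in $\{|y|\leq C|x|\}$. A solution $y(x)$ issued from a point of $M$ then continues along every path in a small punctured disc, with $|y(x)|\leq C|x|$. The difference $d$ of two of its determinations satisfies $x^{k+1}d'=(1+O(x))d$. If $d\not\equiv0$, it is unbounded along a ray where $x^k<0$. So $y(x)$ is single-valued and its graph is a separatrix contained in $M$, a contradiction.
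\end{proof}

\begin{prop}\label{plane}
Let $\G$ be a germ of foliation on $(\C^2,0)$, singular or not, and let $\sigma$ be any reduction of $\G$ involving at least one blow-up. Let $M$ be a closed union of leaves of a punctured ball which contains no separatrix. Then the closure of $\sigma^{-1}(M)$ meets $\sigma^{-1}(0)$ only at nodal singular points.
\end{prop}

\begin{proof}
Let $K$ be the intersection of this closure with $\sigma^{-1}(0)$. Suppose that $K$ contains a regular point or a non-nodal singular point. By invariance in the first case, and by Lemma~\ref{reduced} in the second, the closure contains a germ of invariant curve at this point. As $M$ contains no separatrix, this germ lies in $\sigma^{-1}(0)$. So $K$ contains a component of the divisor, and for the same reason all the components contained in $K$ are invariant. Let $E'$ be a connected component of their union.

Let $p$ be a singular point of the foliation lying on a single component $D$ of $E'$. By Lemma~\ref{reduced}, either $p$ is nodal or it is a saddle-node with strong separatrix $D$. In both cases the Camacho-Sad index $\CS(D,p)$ is real and non-negative.

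We conclude by the usual argument, see \cite{CS,To}. The intersection form being negative definite, there are $m_D>0$ such that $\sum_{D\subset E'}m_DD$ has negative degree on each component of $E'$. The index formula gives
\[
\sum_{p\in D}\mathrm{Re}\,\CS(D,p)=D\cdot D<-\sum_{D'}\frac{m_{D'}}{m_D}\,,
\]
where $D'$ runs over the neighbors of $D$ in $E'$. Thus we can choose for each $D$ a corner $p=D\cap D'$ of $E'$ with $\mathrm{Re}\,\CS(D,p)<-m_{D'}/m_D$. Since $E'$ is a tree, it has fewer corners than components, and some corner is chosen twice. The product of the two indices at this corner has modulus greater than $1$. But at a reduced singular point this product is $0$ or $1$.
\end{proof}

\section{Reduction of singularities and nodal curves}\label{secRed}

\subsection{Generic equireduction}\label{secEqui}
A germ of foliation is \textbf{dicritical} if some sequence of blow-ups with smooth invariant centers creates a non-invariant exceptional component. We use the following results of Cano and Mattei \cite{CM}, see also \cite{CC,CRS}.
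\begin{enumerate}[(E1)]
\item A non-dicritical germ has finitely many invariant hypersurfaces, and each of its analytic integral curves not contained in the singular locus lies in one of them.
\item Let $C$ be a codimension two component of $\Sing(\F)$ along which $\F$ is generically non-dicritical. At the points of $C$ outside an analytic set of codimension at least three, $\F$ is \textbf{equireducible}: a sequence of blow-ups with smooth centers \'etale over $C$, and with invariant exceptional divisors, turns it into a foliation which is locally the product of a regular or reduced plane foliation by a polydisc. Conversely, a germ with such a reduction is non-dicritical.
\item At such a point the equireduction induces a reduction of every section transverse to $C$, and each separatrix of a transverse plane section is the trace of a unique germ of irreducible invariant hypersurface.
\end{enumerate}
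The component $C$ is tame when it is as in (E2) and none of the plane models is nodal. Blowing up a nodal point always produces a nodal point, and blowing up a regular or reduced non-nodal point never does. So this condition can be read on any reduction of a transverse plane section.

\subsection{Simple points}\label{secSimple}
Let now $n=3$. We blow up the origin and then apply the reduction theorem of Cano \cite{Ca}. Over a small ball $B$ we get a composition $\pi:Y\to B$ of blow-ups with smooth invariant centers, whose exceptional divisor $E$ has simple normal crossings. The fiber $E_0:=\pi^{-1}(0)$ is the union of the compact components of $E$. We write $\F^\sharp:=\pi^*\F$, and we call \textbf{dicritical} the non-invariant components of $E$. Every point $y\in E$ is \textbf{simple}, which gives the following properties \cite{Ca,CC}.
\begin{enumerate}[(S1)]
\item There are an integer $\tau\in\{1,2,3\}$, the \textbf{type} of $y$, and holomorphic coordinates in which $\F^\sharp$ is defined by a form involving only $x_1,\ldots,x_\tau$. The dicritical components through $y$ are among the planes $x_j=0$, $j>\tau$. The invariant ones are $x_1=0,\ldots,x_e=0$, with $e=\tau$ or $e=\tau-1$. The point is regular if $\tau=1$, and it is the product of a reduced plane singularity by a disc if $\tau=2$.
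\item In suitable formal coordinates $\F^\sharp$ is defined by
\[
x_1\cdots x_\tau\sum_{i=1}^\tau(\lambda_i+b_i)\frac{dx_i}{x_i}\,,\qquad b_i(0)=0\,,
\]
where the \textbf{residues} $\lambda_i$, defined up to a common factor, satisfy one of two conditions:
\begin{itemize}
\item[(A)] all the $b_i$ vanish, and $\sum m_i\lambda_i\neq0$ for every non-zero $m\in\N^\tau$,
\item[(B)] the $\lambda_i$ are non-negative integers, not all zero.
\end{itemize}
The formal invariant surfaces at $y$ are the planes $x_i=0$, $i\leq\tau$. Their pairwise intersections are the singular curves, which have type $2$ outside $y$. Blowing up a simple point of type $3$ gives only simple points.
\item A singular point with $e=\tau-1$ is a \textbf{trace point}. The formal invariant surface not contained in $E$ is its \textbf{trace surface}. The trace points form a closed analytic curve. If the trace surface converges at one point of a connected component of this curve, it converges at all of them, and these germs glue together. An analytic integral curve through a singular point, not contained in $E$, lies in the trace surface, which then converges.
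\end{enumerate}
A point of type $2$ is nodal exactly when $\lambda_1/\lambda_2$ is real and negative, and this property is constant along a singular curve. Near a point satisfying (A) the singular points of type $2$ are non-degenerate, so by (S3) all its invariant surfaces converge.

We take $B$ so small that every component of $E$, and every singular curve of $\F^\sharp$, meets $E_0$. The set $A:=\pi(E)$ is the origin or a curve, and it contains $\Sing(\F)$.

\subsection{Closed nodal curves}

\begin{defin}\label{defclosed}
A \textbf{closed nodal curve} is a compact connected curve $\Gamma\subset E_0$ meeting no dicritical component, such that every $y\in\Gamma$ satisfies (A) with real residues, and the germ of $\Gamma$ at $y$ is the union of the curves $x_i=x_j=0$ for which $\lambda_i\lambda_j<0$.
\end{defin}

Thus exactly two branches of $\Gamma$ pass through each of its points of type $3$. This is the compact case of the nodal components of \cite{CRS}.

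\begin{prop}\label{maxprinciple}
The strict transform of a generic plane through the origin meets no closed nodal curve.
\end{prop}

\begin{proof}
Let $\Gamma$ be a closed nodal curve, with irreducible components $\Gamma_i$, which are smooth. The invariant surfaces through its points form a normal crossing divisor $\mathcal S$ in a neighborhood of $\Gamma$. We call \textbf{adapted} a divisor with real coefficients supported on $\mathcal S$. Two branches $S'$ and $S''$ of $\mathcal S$ contain $\Gamma_i$. They are well defined along the whole of $\Gamma_i$, because at least one of them is a component of $E$. At each point $y\in\Gamma_i$ of type $3$ there is a third branch $S_y$, transverse to $\Gamma_i$.

\medskip

\noindent\textit{-Step 1: two divisors of degree zero.}
No dicritical component meets $\Gamma$. So we can write locally $\pi^*\omega=\varphi\,\eta$, where $\eta$ is a logarithmic form along $\mathcal S$ with non-vanishing residues and $\varphi$ is an equation of an adapted divisor $\Phi$. Since $\pi^*\omega$ is holomorphic, all the multiplicities of $\Phi$ are at least $1$. The residues along $S'$ of the local forms $\eta$ define a nowhere vanishing section of $\mathcal O(-\Phi)$ over $\Gamma_i$. Hence
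\begin{equation}\label{degPhi}
\Phi\cdot\Gamma_i=0\,.
\end{equation}

Normalize $\eta$ so that its residue along $S'$ is $1$. Its residue along $S''$ is then a holomorphic function on $\Gamma_i$, hence a constant $\lambda''<0$. Let $\lambda_y\in\R^*$ be its residue along $S_y$ at $y$. Near $\Gamma_i$ we put $R_i:=S'+\lambda''S''+\sum_y\lambda_yS_y$, and we claim that
\begin{equation}\label{degR}
R_i\cdot\Gamma_i=0\,.
\end{equation}
Indeed, choose meromorphic sections of the conormal bundles of $S'$ and $S''$ over $\Gamma_i$. Write them locally as $h'x'$ and $h''x''$, where $x'$ and $x''$ are equations of $S'$ and $S''$. The expression
\[
\Big(\eta-\frac{dx'}{x'}-\lambda''\frac{dx''}{x''}\Big)\Big|_{\Gamma_i}-\frac{dh'}{h'}-\lambda''\frac{dh''}{h''}
\]
defines a global meromorphic form on $\Gamma_i$. The sum of its residues is $\sum_y\lambda_y+S'\cdot\Gamma_i+\lambda''S''\cdot\Gamma_i$, which gives (\ref{degR}).

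\medskip

\noindent\textit{-Step 2: a positivity property.}
If an adapted divisor $\Delta$ has multiplicities $m'$ and $m''$ along $S'$ and $S''$, we set
\[
v_i(\Delta):=m'+m''/|\lambda''|\,.
\]
Exchanging $S'$ and $S''$ multiplies this linear form by a positive constant. We claim:
\begin{enumerate}
\item[$(\star)$] if $v_i(\Delta)=0$ and $v_j(\Delta)\geq0$ for every $\Gamma_j$ meeting $\Gamma_i$, then $\Delta\cdot\Gamma_i\geq0$, and equality holds only if all these $v_j(\Delta)$ vanish.
\end{enumerate}
As $v_i(\Delta)=0$, near $\Gamma_i$ we have $\Delta=m'R_i+\sum_y\mu_yS_y$ with $\mu_y\in\R$. By (\ref{degR}), $\Delta\cdot\Gamma_i=\sum_y\mu_y$. The second branch $\Gamma_j$ of $\Gamma$ at $y$ is the intersection of $S_y$ with the one of $S'$, $S''$ whose residue has sign opposite to that of $\lambda_y$. The multiplicities of $R_i$ at $y$ are the residues, so $v_j$ vanishes on the germ of $R_i$ at $y$. Therefore $v_j(\Delta)$ is a positive multiple of $\mu_y$, and $(\star)$ follows.

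\medskip

\noindent\textit{-Step 3: the maximum principle.}
Let $\ell$ be a generic linear form on $\C^3$. Since $\pi$ begins with the blow-up of the origin, the divisor of $\ell\circ\pi$ is $Z+H$, where $Z$ is supported on $E_0$ and the strict transform $H$ moves without base points. So $H$ contains no $\Gamma_i$, the divisor $Z$ is adapted near $\Gamma$, and $Z\cdot\Gamma_i=-H\cdot\Gamma_i\leq0$.

All the numbers $v_i(\Phi)$ are positive. Let $c$ be the minimum of the ratios $v_i(Z)/v_i(\Phi)$, and put $\Delta:=Z-c\,\Phi$. If the minimum is attained at $i$, then $(\star)$ and (\ref{degPhi}) give
\[
0\leq\Delta\cdot\Gamma_i=-H\cdot\Gamma_i\leq0\,.
\]
Thus $H\cdot\Gamma_i=0$, and the minimum is also attained at every $\Gamma_j$ meeting $\Gamma_i$. By connectedness $H\cdot\Gamma_i=0$ for all $i$, that is, $H\cap\Gamma=\emptyset$.
\end{proof}

\section{Proof of the Main Theorem}\label{secProof}

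We may assume that the origin is singular, since otherwise property (1) holds. We may also replace $U$ by an arbitrarily small ball $B$, because a free leaf of $B$ is contained in a free leaf of $U$.

\subsection{Dimension three}
In this case we prove slightly more.

\begin{teo}\label{dim3}
Let $n=3$ and let $M$ be a closed invariant set with $0\in\ov M$, containing neither a germ of invariant surface at the origin nor a free leaf. Then:
\begin{enumerate}[(a)]
\item for a generic plane $\Sigma$ through the origin, the lift of $M\cap\Sigma$ to the reduction of $\F|_\Sigma$ accumulates on the exceptional divisor, and only at nodal points;
\item $\ov M$ meets a wild curve at points different from the origin and arbitrarily close to it.
\end{enumerate}
\end{teo}

\begin{proof}
We use the notations of Section~\ref{secSimple} and we put
\[
M_0:=\pi^{-1}(M)\setminus E\,,\qquad N:=\text{closure of $M_0$ in $Y$}\,,\qquad K:=N\cap E_0\,.
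\]
A plaque of $\F^\sharp$ not contained in $E$ stays connected when $E$ is removed. Hence $N\setminus\Sing(\F^\sharp)$ is a closed invariant set of $\F^\sharp$, with closure $N$. We have $N\setminus E=M_0$, $\pi(N)=\ov M$ and $K\neq\emptyset$.

We shall use the following remark twice. \textit{If $y\in K$ lies on a dicritical component $D$, then arbitrarily close to $y$ there are points of $N\cap D$ lying on no other component of $E$.} Indeed, in the coordinates (S1) we have $D=\{x_j=0\}$ with $j>\tau$, and it suffices to move a point of $M_0$ close to $y$ along $\partial_{x_j}$, which is tangent to $\F^\sharp$.

\medskip

\noindent\textit{-Step 1: $K$ meets no compact dicritical component.}
Otherwise the remark gives a point $y'\in N$ lying on such a component $D$ and on no other one. Every plaque near $y'$ is transverse to $D$, so it contains a germ of curve transverse to $D$. The image of this germ by $\pi$ is an analytic curve through the origin contained in a leaf. The plaque through $y'$ therefore gives a free leaf of $M$, a contradiction.

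\medskip

\noindent\textit{-Step 2: $N$ contains no convergent trace surface, and no leaf of $M$ contains a germ of curve at the origin which is not contained in $A$.}
Suppose that $N$ contains a convergent trace surface. Every trace curve meets $E_0$, so by (S3) and invariance we may assume that this happens at a point $y\in E_0$. Let $T$ be the connected component of $y$ in the compact set of trace points of $E_0$. The trace surfaces along $T$ converge and glue into a surface $S\subset N$. In particular $T\subset K$.

By Step 1 the compact components meeting $T$ are invariant. They cut $S$ along trace curves, so that $S\cap E_0=T$ near $T$. Thus $S$ is a closed analytic subset of a neighborhood of $E_0$. By the proper mapping theorem $\pi(S)$ is a germ of invariant surface at the origin. It is contained in $M$, a contradiction.

Now a curve as in the statement lifts to an integral curve, not contained in $E$, through a point $y\in K$. By Step 1 the point $y$ lies on an invariant component, so it is singular. By (S3) the curve lies in a convergent trace surface, and this surface is contained in $N$. We have just excluded this.

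\medskip

A generic plane $\Sigma$ meets $A$ only at the origin. By Lemma~\ref{section} the set $M\cap\Sigma$ accumulates at the origin, and by Step 2 it contains no separatrix of $\F|_\Sigma$. Assertion (a) follows from Proposition~\ref{plane}.

\medskip

\noindent\textit{-Step 3: $N$ contains no compact component of $E$.}
Suppose that it contains such a component $D$, which is invariant by Step 1. Take a germ of smooth curve transverse to $D$ at a generic point, and let $t\mapsto c(t)$ be its image by $\pi$. This curve is not invariant and is not contained in $A$. By invariance of $M_0$ there are $t_k\to0$, $t_k\neq0$, with $c(t_k)\in M$.

Choose a vector $e$ such that the projection along $e$ is finite on $A$ and does not send the curve $c$ into the image of $A$. The map $g(t,s):=c(t)+se$ satisfies $g^{-1}(A)=\{0\}$. So $g^{-1}(M)$ is a closed union of leaves of $g^*\F$ in a punctured ball, and by Step 2 it contains no separatrix. The axis $\{s=0\}$ is not invariant. Hence $g^*\F$ has a reduction in which the strict transform of this axis meets the divisor at a regular point. The lifts of the points $(t_k,0)$ converge to that point, contradicting Proposition~\ref{plane}.

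\medskip

From now on we suppose that (b) is false. After shrinking $B$ we have:
\begin{equation}\label{hyp}
\ov M\text{ meets the wild curves only at the origin.}
\end{equation}
If a branch $C$ of $A$ is not a wild singular curve, then at its generic point $\F$ is regular or is as in (E2) without nodal model. Consequently the components of $E$ that dominate $C$ are invariant, and the singular curves of $\F^\sharp$ that dominate $C$ are not nodal.

\medskip

\noindent\textit{-Step 4: $K$ meets no dicritical component, and $N$ contains no component of $E$.}
Only the non-compact components remain to be considered. A non-compact dicritical component dominates a wild curve. If it met $K$, the remark preceding Step 1 would contradict (\ref{hyp}).

Suppose that $N$ contains a non-compact component $D$. The curve $C:=\pi(D)$ is contained in $\ov M$, so it is not wild, and $D$ is invariant. Let $\Sigma$ be a plane transverse to $C$ at a generic point $p$. Over $(\Sigma,p)$ the map $\pi$ induces a reduction of $\F|_\Sigma$ without dicritical component. The lift of $M\cap\Sigma$ accumulates at regular points of $D\cap\pi^{-1}(\Sigma)$. By Proposition~\ref{plane}, $M$ contains a separatrix of $\F|_\Sigma$ at $p$. Its lift passes through a trace point and lies in a convergent trace surface, which is then contained in $N$. This contradicts Step 2.

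\medskip

\noindent\textit{-Step 5: the connected components of $K$ are closed nodal curves.}
By Steps 2, 3 and 4, and by invariance, $N$ contains no regular point of an invariant component or of a convergent trace surface. In particular every point of $K$ is singular. Near a point of type $2$ the set $N$ is a product. If it contains this point, it contains the singular curve through it, and this curve is nodal by Lemma~\ref{reduced}. It is also compact, since otherwise its image would be a wild curve contained in $\ov M$. This gives the required description at the points of type $2$.

Let $y\in K$ be a point of type $3$ and let $S$ be a convergent invariant surface through $y$. By Lemma~\ref{section} the point $y$ is not isolated in $N\cap S$, and $N\cap S$ consists of singular points. Therefore:
\begin{enumerate}
\item[$(\star\star)$] one of the two singular curves of $S$ through $y$ is contained in $K$ and is nodal.
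\end{enumerate}

Let us blow up $y$. We get another reduction, to which everything above applies. The new component $D'$ is invariant, with residue $\Lambda:=\lambda_1+\lambda_2+\lambda_3\neq0$. Its singular curves are three lines, with residues $(\Lambda,\lambda_i)$. The closure of the lift of $M_0$ meets $D'$, and by Lemma~\ref{section} this intersection has no isolated point. So one of the three lines is nodal:
\begin{equation}\label{negative}
\lambda_i/\Lambda\in\R_{<0}\quad\text{for some }i\,.
\end{equation}
This excludes case (B). Hence $y$ satisfies (A), and its three invariant surfaces converge.

By $(\star\star)$ we may assume that $x_1=x_2=0$ is contained in $K$ and that $\lambda_1>0>\lambda_2$. Condition (A) gives $\lambda_1+\lambda_2\neq0$. If $\lambda_3$ were not real, none of the three numbers $\lambda_i/\Lambda$ would be real, contrary to (\ref{negative}). So all the residues are real, and exactly one of the two singular curves of $\{x_3=0\}$ is nodal. By $(\star\star)$ it is contained in $K$, whereas the other one meets $N$ only at $y$. This is the description required in Definition~\ref{defclosed}.

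\medskip

Finally, a generic plane contains points of $M\setminus A$ tending to the origin, so its strict transform meets $K$. This contradicts Step 5 and Proposition~\ref{maxprinciple}.
\end{proof}

\subsection{Higher dimension}
Let $n>3$ and suppose that property (3) of the Main Theorem does not hold. Let $P$ be a generic three-dimensional linear subspace. Outside the origin, and close to it, $P$ has the following properties:
\begin{itemize}
\item it is transverse to $\F$ at the regular points, by the transversality theorem of Mattei and Moussu \cite{MaMo},
\item it meets $\Sing(\F)$ only at smooth points of codimension two components, and transversally,
\item it meets the tame components only at points where $\F$ is equireducible.
\end{itemize}
By (E2) and (E3), the intersection of $P$ with a tame component consists of tame curves of $\F|_P$. The set $M\cap P$ is a closed invariant set of $\F|_P$. It is adherent to the origin by Lemma~\ref{section}, applied to a generic plane of $P$. By Theorem~\ref{dim3} it contains a free leaf of $\F|_P$ or a germ of invariant surface.

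In the first case, transversality shows that the corresponding leaf of $\F$ is free, and (2) holds.

In the second case let $S\subset P$ be an irreducible invariant surface through the origin contained in $M$. We extend it as in \cite{CM}. Fix a small sphere of $P$ centered at the origin. At each point $p$ of $S$ on this sphere there is a unique germ of invariant hypersurface of $\F$ whose trace on $P$ is the germ of $S$. If $p$ is regular, it is the plaque through $p$. Otherwise $p\in\ov M$ lies on a tame component, and we apply (E3) to $\F$ and to $\F|_P$ with the same transverse plane.

By uniqueness and compactness these germs glue into a closed invariant hypersurface $\widetilde S$ of $W\times\Delta$, where $W$ is a thin spherical shell of $P$ and $\Delta\subset\C^{n-3}$ is a small polydisc. Since $\dim P=3$, we have $H^1(W\times\Delta,\mathcal O)=0$, see \cite{AG}, and $H^2(W\times\Delta,\Z)=0$. So $\widetilde S$ is the zero set of a holomorphic function. By the theorem of Hartogs this function extends to the product of the ball of $P$ by $\Delta$, and the extension vanishes on $S$.

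Let $S'$ be an irreducible component of its zero set containing $S$. It passes through the origin, and it is invariant because it meets $W\times\Delta$. The connected set $S'\setminus\Sing(\F)$ lies in one leaf and meets $M$. Thus (1) holds, and the Main Theorem is proved.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary A]
Suppose that there is no invariant hypersurface and no wild component, and let $B$ be a small ball. The union of the free leaves of $B$ is open, so the other leaves form a closed invariant set $M$. It has none of the three properties of the Main Theorem, hence $0\notin\ov M$. The leaves of the neighborhood $B\setminus\ov M$ are leaves of $B$, and they are all free.
\end{proof}

\begin{proof}[Proof of Corollary B]
The leaves that avoid the discs form a closed invariant set $M$ containing no invariant hypersurface. By (E1) only finitely many leaves contain a curve through the origin, so there is no free leaf. By the Main Theorem $0\notin\ov M$.
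\end{proof}

\section{Foliations without invariant surface}\label{secEx}

\subsection{Conic models}

\begin{defin}
A complex number $\beta$ is \textbf{admissible} if there is a foliation $\G_\beta$ on $\PP^2$, with homogeneous coordinates $[u:v:w]$, such that:
\begin{enumerate}[(i)]
\item the line $\{w=0\}$ is its only invariant algebraic curve,
\item its singular points are non-degenerate, with non-rational ratios of eigenvalues,
\item $[1:0:0]$ is a linearizable singular point, with Camacho-Sad index $\beta$ along $\{w=0\}$.
\end{enumerate}
\end{defin}

\begin{lema}\label{admissible}
The non-admissible numbers lie in the union of a countable set and of a subset of $\R$ of measure zero.
\end{lema}

\begin{proof}
A generic quadratic vector field on $\C^2=\{w\neq0\}$ defines a foliation satisfying (i) and (ii), see \cite[\S25]{IY}. The failure of these properties is a countable union of constructible conditions. It therefore takes place inside a countable union of proper algebraic subsets.

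A linear change of coordinates puts a singular point at $[1:0:0]$. So the same is true in the vector space $Q$ of the quadratic vector fields having a singular point there. The index at this point is a non-constant rational function on $Q$. A proper algebraic subset of $Q$ contains irreducible components of only finitely many of its level sets. Hence every $\beta$ outside a countable set is the index of a foliation satisfying (i) and (ii). The singular point is linearizable by the theorem of Poincar\'e if $\beta\notin\R$, and by those of Poincar\'e and Siegel for almost every $\beta\in\R$.
\end{proof}

Let $\mathcal C_\beta$ be the cone over $\G_\beta$, a foliation on $\C^3$. The radial vector field is tangent to it, hence to each of its invariant surfaces. A germ of invariant surface at the origin is thus a cone over an invariant algebraic curve. So \textit{the plane $\{w=0\}$ is the only germ of invariant surface of $\mathcal C_\beta$ at the origin.}

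\subsection{A surgery on the separatrices}

\begin{teo}\label{surgery}
Let $\F_0$ be a non-dicritical germ on $(\C^2,0)$, and let $\sigma$ be a reduction of $\F_0$ involving at least one blow-up. Suppose that each singular point $q$ of $\sigma^*\F_0$ which is not a corner is linearizable, with an index $\alpha_q$ along the divisor such that $\alpha_q-1$ is admissible. Then there are a germ of foliation $\F$ on $(\C^3,0)$ and a composition of blow-ups of curves $\pi:Y\to(\C^3,0)$ such that:
\begin{enumerate}[(a)]
\item $\pi^{-1}(0)$ is a curve isomorphic to $\sigma^{-1}(0)$, and along the complement of small discs around the points $q$ the foliation $\pi^*\F$ is isomorphic to the product of $\sigma^*\F_0$ by $(\C,0)$,
\item $\F$ has no invariant surface and no generically dicritical singular curve.
\end{enumerate}
\end{teo}

\begin{proof}
We start from the product of $\sigma^*\F_0$ by $(\C,0)$, and we denote by $z$ the coordinate on the second factor.

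\medskip

\noindent\textit{-Step 1: the gluing map.}
Fix one of the points $q$ and write $\alpha=\alpha_q$. Choose coordinates $(x,y)$ at $q$ in which the divisor is $\{y=0\}$ and $yx^{-\alpha}$ is a first integral. Let $(V,W)$ be linearizing coordinates for $\G_{\alpha-1}$ at $[1:0:0]$, in which the invariant line is $\{W=0\}$ and $WV^{1-\alpha}$ is a first integral. They are holomorphic functions of $(v/u,w/u)$, and $W$ is the product of $w/u$ by a unit.

Consider the piece of parabola
\[
L_q:=\{(u,u^2,0)\;;\;|u|\leq r\}\subset\C^3\,,
\]
with $r$ small. Its point of parameter $u\neq0$ projects to $[1:u:0]$, which is close to $[1:0:0]$. So the map
\[
\Psi_q(u,v,w):=(x,y,z):=\big(V,\;VW,\;v-u^2\big)
\]
is defined near $L_q\setminus\{0\}$. On $L_q$ we have $y=z=0$, and $x=V(u,0)$ extends to a holomorphic coordinate vanishing at $u=0$. In the coordinates $(u,w,z)$ of $\C^3$ we have $v/u=u+z/u$, and along $L_q$
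\begin{equation}\label{normal}
\frac{\partial y}{\partial w}=\frac{V(u,0)}{u}\cdot(\text{a unit})\,.
\end{equation}
This extends to a non-vanishing holomorphic function on the whole disc $L_q$. Hence $\Psi_q$ is a biholomorphism from a neighborhood of the annulus $\{r/2\leq|u|\leq r\}$ of $L_q$ onto a neighborhood of an annulus of the divisor surrounding $q$. It preserves $z$ and sends $\{w=0\}$ to $\{y=0\}$. Since $yx^{-\alpha}=WV^{1-\alpha}$, it sends $\mathcal C_{\alpha-1}$ to the product foliation.

\medskip

\noindent\textit{-Step 2: gluing and contraction.}
For each $q$ we remove from $\sigma^{-1}(0)\times\{0\}$ the inner disc bounded by this annulus. We glue in its place, by means of $\Psi_q$, the germ of $(\C^3,\mathcal C_{\alpha-1})$ along $L_q$. We obtain a germ of threefold $Y$ along a compact curve $L\simeq\sigma^{-1}(0)$. It carries a foliation, a submersion $z:Y\to(\C,0)$, and an invariant normal crossing divisor $E$ with $E\cap\{z=0\}=L$.

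Each component of $E$ is a $\PP^1$-bundle over $(\C,0)$. By (\ref{normal}) the components of $L$ have the same self-intersections in $\{z=0\}$ as those of $\sigma^{-1}(0)$. By the criterion of Nakano and Fujiki \cite{FN}, a $\PP^1$-bundle whose normal bundle has degree $-1$ on the fibers can be blown down to a smooth curve in a smooth threefold. We may therefore contract the components of $E$ one after the other, in the order in which $\sigma$ contracts those of $\sigma^{-1}(0)$.

This gives $\pi:Y\to(\C^3,0)$, with $\pi^{-1}(0)=L$ and $\pi(E)$ a smooth curve. The foliation descends to the complement of this curve, and extends across it because the curve has codimension two. We get a germ $\F$ satisfying (a).

\medskip

\noindent\textit{-Step 3: invariant surfaces and singular curves.}
The strict transform of an invariant surface of $\F$ would give, at some point of $L$, a germ of invariant surface not contained in $E$. There is no such germ at a regular point, since $E$ is invariant. There is none at a corner, where the foliation is a product and both separatrices lie in the divisor. The only other singular points on $L$ are the vertices of the cones, and there the only invariant surface is $\{w=0\}\subset E$.

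Finally, outside these vertices the foliation on $Y$ is everywhere locally the product of a regular or reduced plane foliation by a disc, by property (ii) of the $\G_\beta$. The divisor $E$ being invariant, $\F$ is non-dicritical at the generic point of each of its singular curves.
\end{proof}

\subsection{Failure of the unconditional alternative}

\begin{proof}[Proof of Theorem C]
Let $\F_0$ be the linear foliation with first integral $y_0x_0^{-\lambda}$, where $1<\lambda<2$ is irrational. We blow up the origin and then the nodal point that appears. In the chart $(x_0,y_0)=(xy,xy^2)$ the two exceptional components are the axes, and the first integral becomes $y^{2-\lambda}x^{1-\lambda}$. So the corner is nodal, with first integral $yx^{-\mu}$, where
\[
\mu=\frac{\lambda-1}{2-\lambda}>0
\]
is irrational. Each component has exactly one other singular point. These two points are linear saddles, with indices $-1/(2-\lambda)$ and $\lambda/(1-\lambda)$. By Lemma~\ref{admissible}, Theorem~\ref{surgery} applies for almost every $\lambda$. It provides a germ $\F$ without invariant surface and without generically dicritical singular curve.

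Near the corner, $\pi^*\F$ is still defined by the first integral $yx^{-\mu}$, in coordinates $(x,y,z)$. For a small $\varepsilon>0$ consider the open set
\[
\Omega:=\Big\{\tfrac12|x|^\mu<|y|<2|x|^\mu,\ \ |x|<\varepsilon,\ \ |z|<\varepsilon\Big\}\subset Y\setminus E\,.
\]
The part of its boundary where $|x|=\varepsilon$ or $|z|=\varepsilon$ is compact and disjoint from $\pi^{-1}(0)$. Let $U$ be any open neighborhood of the origin that avoids the image of this compact set. The function $|y|/|x|^\mu$ is constant on the leaves, so $\pi(\Omega)\cap U$ is an open union of leaves of $\F|_U$. It is adherent to the origin.

Suppose that one of these leaves contains an analytic curve through the origin. This curve lifts to a holomorphic arc $(x(t),y(t),z(t))$ tending to the corner, the only point of $\ov\Omega\cap\pi^{-1}(0)$. Along it we have $|y(t)|=c\,|x(t)|^\mu\neq0$ for $t\neq0$. The vanishing orders of $x(t)$ and $y(t)$ are then positive integers with ratio $\mu$, which is impossible.
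\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A. Andreotti, H. Grauert, \textit{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962).

\bibitem{CR} C. Camacho, R. Rosas, \textit{Invariant sets near singularities of holomorphic foliations}, Ergodic Theory Dynam. Systems \textbf{36} (2016).

\bibitem{CS} C. Camacho, P. Sad, \textit{Invariant varieties through singularities of holomorphic vector fields}, Ann. of Math. \textbf{115} (1982).

\bibitem{Ca} F. Cano, \textit{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. \textbf{160} (2004).

\bibitem{CC} F. Cano, D. Cerveau, \textit{Desingularization of non-dicritical holomorphic foliations and existence of separatrices}, Acta Math. \textbf{169} (1992).

\bibitem{CM} F. Cano, J.-F. Mattei, \textit{Hypersurfaces int\'egrales des feuilletages holomorphes}, Ann. Inst. Fourier \textbf{42} (1992).

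\bibitem{CMR} F. Cano, J.-F. Mattei, M. Ravara-Vago, \textit{Invariant hypersurfaces and nodal components for codimension one singular foliations}, Rev. R. Acad. Cienc. Exactas F\'{\i}s. Nat. Ser. A Mat. (2020).

\bibitem{CRV} F. Cano, M. Ravara-Vago, \textit{Local Brunella's alternative II. Partial separatrices}, Int. Math. Res. Not. (2015).

\bibitem{CRS} F. Cano, M. Ravara-Vago, M. Soares, \textit{Local Brunella's alternative I. RICH foliations}, Int. Math. Res. Not. (2015).

\bibitem{FN} A. Fujiki, S. Nakano, \textit{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. \textbf{7} (1971/72).

\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \textit{Lectures on analytic differential equations}, Grad. Stud. Math. \textbf{86}, Amer. Math. Soc. (2008).

\bibitem{J} J.-P. Jouanolou, \textit{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. \textbf{708}, Springer (1979).

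\bibitem{LN1} A. Lins Neto, \textit{Construction of singular holomorphic vector fields and foliations in dimension two}, J. Differential Geom. \textbf{26} (1987).

\bibitem{LN2} A. Lins Neto, \textit{A note on projective Levi flats and minimal sets of algebraic foliations}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem{MM} D. Mar\'{\i}n, J.-F. Mattei, \textit{Monodromy and topological classification of germs of holomorphic foliations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem{MMS} D. Mar\'{\i}n, J.-F. Mattei, \'E. Salem, \textit{Topological moduli space for germs of holomorphic foliations II: universal deformations}, arXiv preprint (2021).

\bibitem{MMSsurvey} D. Mar\'{\i}n, J.-F. Mattei, \'E. Salem, \textit{Topology of singular foliation germs in $\C^2$}, in Handbook of Geometry and Topology of Singularities V: Foliations (2024), arXiv:2301.10698.

\bibitem{MaMo} J.-F. Mattei, R. Moussu, \textit{Holonomie et int\'egrales premi\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{13} (1980).

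\bibitem{To} M. Toma, \textit{A short proof of a theorem of Camacho and Sad}, Enseign. Math. \textbf{45} (1999).

\end{thebibliography}

\end{document}
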